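\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb}
\newenvironment{proof}{\noindent\textbf{Proof\ }}{\hspace*{\fill}$\Box$\medskip}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newcommand{\emp}{\varnothing}
\begin{document}

\title{Thoma's Theorem\\ for the Six-Vertex Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the Gibbs measures of the six-vertex model in a half-plane, with a domain wall on the boundary and no paths entering or leaving at the sides, for all positive Boltzmann weights with $\Delta<1$. The extreme measures are indexed by the parameters $(\alpha,\beta,\gamma)$ of the Edrei-Thoma theorem, and a law of large numbers recovers these parameters from the lattice paths. Every nonnegative eigenvector of the commuting transfer matrices is obtained from the domain wall by running the XXZ Hamiltonian in imaginary time and then applying a possibly infinite product of creation operators. At the free Fermionic point the eigenvectors are Schur functions, and we obtain a new proof of the Edrei-Thoma theorem. The argument rests on the Yang-Baxter equation and positivity, so it applies equally to square ice and to the whole disordered and antiferroelectric regimes.
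\end{abstract}

The Yang-Baxter equation produces commuting transfer matrices, and the Bethe Ansatz produces eigenvectors for them \cite{Baxter}. On an infinite lattice the nonnegative eigenvectors have a special role, since they give rise to Gibbs measures. One would like to know whether the Bethe Ansatz finds all of them.

When Baxter's invariant $\Delta$ vanishes, this is a question about symmetric functions. Brubaker, Bump and Friedberg \cite{BBF} used the Yang-Baxter equation to evaluate free Fermionic partition functions, with boundary given by a partition, as Schur polynomials times a simple factor. If the rows are infinite, the transfer matrix acts as multiplication in the ring of symmetric functions \cite{BS,Hardt}. Nonnegative eigenvectors then come from homomorphisms of this ring that are nonnegative on all Schur functions $s_\lambda$.

Such homomorphisms are classified by the theorem of Edrei \cite{ASW,Edrei} and Thoma \cite{Thoma}, which also describes the totally nonnegative triangular Toeplitz matrices and the characters of the infinite symmetric group. A \emph{Thoma parameter} is a triple $\omega=(\alpha,\beta,\gamma)$ with
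\[
\alpha_1\geqslant\alpha_2\geqslant\cdots\geqslant0,\qquad
\beta_1\geqslant\beta_2\geqslant\cdots\geqslant0,\qquad
\gamma\geqslant0,\qquad \sum_i(\alpha_i+\beta_i)<\infty .
\]
The theorem says that the homomorphisms in question are the maps $s_\lambda\mapsto s_\lambda(\omega)$ determined by
\[
\sum_{j\geqslant0}s_{(j)}(\omega)z^j=e^{\gamma z}\prod_i\frac{1+\beta_iz}{1-\alpha_iz}.
\]

We will show that the same parameters govern the six-vertex model for every $\Delta<1$. The transfer matrices $T(x)$, $x>0$, act on functions on the set of partitions. Put
\begin{equation}\label{kappa}
\kappa(x)=x+x^{-1}-2\Delta,\qquad
\varphi_\alpha(x)=1+\frac{\alpha\,\kappa(x)}{1-\alpha x}.
\end{equation}
Theorem~\ref{eigenthm} says that the nonnegative joint eigenvectors are indexed by the Thoma parameters with $\alpha_1\beta_1<1$. The eigenvector $h_\omega$ and its eigenvalue are
\begin{equation}\label{main}
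h_\omega\;\propto\;\Big(\prod_iB_{\alpha_i}C_{\beta_i}\Big)e^{\gamma H}\delta_\emp,
\qquad
\Lambda_\omega(x)=e^{\gamma\kappa(x)}\prod_i\varphi_{\alpha_i}(x)\,\varphi_{\beta_i}(x^{-1}).
\end{equation}
Here $\delta_\emp$ is the domain wall, $H$ is the XXZ Hamiltonian, and $B_\alpha$, $C_\beta$ create a particle and a hole. Thus the Bethe Ansatz, completed by taking limits, finds all the nonnegative eigenvectors.

From this we deduce the classification of Gibbs measures in the half-plane (Theorem~\ref{gibbsthm}). The parameters $\alpha_i$ and $\beta_i$ determine the asymptotic velocities of the $i$-th particle and the $i$-th hole (Theorem~\ref{llnthm}). Schur functions do not disappear when $\Delta\neq0$: the ratio of $h_\omega(\lambda)$ to $s_\lambda(\omega)$ is subexponential in $|\lambda|$ (Theorem~\ref{schurthm}).

For square ice, where all weights equal $1$, the result has an elementary formulation. Consider a random chain of partitions $\emp=\lambda(0)\subseteq\lambda(1)\subseteq\cdots$ in which no step adds a $2\times2$ square. Suppose that for every $n$, given $\lambda(n)$, all earlier histories are equally likely. Then the chain is a mixture of Markov chains indexed by the Thoma parameters with $\alpha_1,\beta_1<1$. In the chain indexed by $\omega$, the $i$-th row grows with speed $\alpha_i/(1-\alpha_i)$ and the $i$-th column with speed $\beta_i/(1-\beta_i)$.

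The proof of Theorem~\ref{eigenthm} has two parts. First we vary the spectral parameter until the eigenvalue blows up. At that point one path escapes to infinity, and the transfer matrix degenerates to a creation operator, which we split off. Second, when no singularity is left, we count tableaux to show that the eigenvalue is $e^{\gamma\kappa(x)}$. Running the Hamiltonian backwards for time $\gamma$ then returns us to the domain wall.

This division follows the classical one. Pole removal for totally positive sequences is due to Aissen, Schoenberg and Whitney \cite{ASW}, and Edrei \cite{Edrei} treated the remaining case by Nevanlinna theory. Vershik and Kerov \cite{VK} interpreted the parameters as frequencies of rows and columns. Kerov, Okounkov and Olshanski \cite{KOO} extended the theorem to Jack polynomials. The work closest to ours is Matveev's proof \cite{Matveev} of Kerov's conjecture for Macdonald polynomials. He also removes poles, and he then shows that newly added boxes tend to be far apart. Our Proposition~\ref{expprop} rests on a similar idea. These works use the ring of symmetric functions, on which a homomorphism is determined by its generating function. We do not have that structure, so we must also prove that an eigenvector is determined by its eigenvalue. The domination argument in Section~\ref{gibbssec} is the one behind the Vershik-Kerov ring theorem.

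On the side of lattice models, the operators $B_\alpha$ and their commutation relation are forms of those in the algebraic Bethe Ansatz; see Borodin and Petrov \cite{BP}. The evolution $e^{\gamma H}\delta_\emp$ was studied by St\'ephan \cite{Stephan}. Translation invariant Gibbs measures, which ours are not, are the subject of Sheffield \cite{Sheffield} and Aggarwal \cite{Aggarwal}. Gorin and Liechty \cite{GL} found the boundary limits for domain wall boundary conditions on a square, and these change character at $\Delta=1$. We do not treat $\Delta\geqslant1$. In that range $\kappa$ has a positive zero, so the spectral parameter cannot be moved freely while keeping the weights positive.

\section{Ice in a Half-Plane}

The columns of our lattice are labeled by $\mathbb Z+\frac12$, and the rows by $1,2,3,\cdots$ from the bottom up. Each edge is occupied or empty. Six configurations are allowed at a vertex, with positive Boltzmann weights as follows.
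\[
\begin{array}{|c|c|c|c|c|c|c|}
\hline
\text{occupied}&\text{none}&\text{all}&\text{bottom,}&\text{left,}&\text{bottom,}&\text{left,}\\
\text{edges}&&&\text{top}&\text{right}&\text{right}&\text{top}\\
\hline
\text{weight}&a_1&a_2&b_1&b_2&c_1&c_2\\
\hline
\end{array}
\]
Put
\begin{equation}\label{params}
\Delta=\frac{a_1a_2+b_1b_2-c_1c_2}{2\sqrt{a_1a_2b_1b_2}},\qquad
x=\sqrt{\frac{b_1b_2}{a_1a_2}}.
\end{equation}
We fix $\Delta<1$ throughout the paper and regard $x$ as a spectral parameter. Then $\kappa(x)>0$ for every $x>0$.

\medbreak\noindent\textbf{Boundary Conditions.} \emph{The vertical edges below the first row are occupied in the negative columns and empty in the positive columns. Each row has only finitely many occupied horizontal edges.}\medbreak

Two fillings of the first $n$ rows with the same top edges differ at finitely many vertices, so the ratio of their Boltzmann weights is defined. A probability measure on states is a \emph{Gibbs measure} if, for every $n$, such fillings have probabilities proportional to their Boltzmann weights.

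We identify a partition $\lambda$ with the row of vertical edges that is occupied in the columns $\lambda_i-i+\frac12$, $i\geqslant1$. The bottom boundary is the empty partition $\emp$, and the edges above the $n$-th row form a partition $\lambda(n)$.

If a row of vertices has $\lambda$ below it and $\mu$ above it, then the occupation number of the horizontal edge at $j\in\mathbb Z$ is the number of boxes of content $j$ in $\mu/\lambda$. Hence $\mu/\lambda$ contains no $2\times2$ square. Equivalently, $\lambda_i\leqslant\mu_i$ and $\mu_{i+1}\leqslant\lambda_i+1$ for all $i$. We call such a skew shape a \emph{strip}. Suppose it has $c$ connected components, $p$ pairs of horizontally adjacent boxes and $r$ pairs of vertically adjacent boxes. Then $c+p+r=|\mu/\lambda|$.

Divide the weight of each vertex by $b_1$ or $a_1$ according as its bottom edge is occupied or empty. The weight of the row becomes
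\[
\Big(\frac{c_1c_2}{a_1b_1}\Big)^c\Big(\frac{b_2}{a_1}\Big)^p\Big(\frac{a_2}{b_1}\Big)^r.
\]
Divide further by $(a_2b_2/a_1b_1)^{|\mu/\lambda|/2}$. Neither division changes the ratios in the definition of a Gibbs measure. We arrive at the \emph{transfer matrix}
\[
T(x)(\lambda,\mu)=\kappa(x)^c\,x^{p-r}
\]
if $\mu/\lambda$ is a strip, and $T(x)(\lambda,\mu)=0$ otherwise. Matrices act on functions by $(Tf)(\lambda)=\sum_\mu T(\lambda,\mu)f(\mu)$. Conjugation of partitions interchanges $T(x)$ and $T(x^{-1})$.

\begin{lemma}\label{commute}
We have $T(x)T(z)=T(z)T(x)$.
\end{lemma}

\begin{proof}
The matrix $T(x)$ is built from the weights $(a_1,a_2,b_1,b_2,c_1,c_2)=(1,x^{-1},1,x,\kappa(x),1)$. Both invariants $(a_1a_2+b_1b_2-c_1c_2)/2a_ib_i$ equal $\Delta$. By \cite[Theorem~1]{BBF}, two sets of weights with the same invariants satisfy the star-triangle relation with a six-vertex matrix $R$. The formula given there yields $a_1(R)=x+z^{-1}-2\Delta$.

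An entry of $T(x)T(z)$ is the partition function of a finite system of two rows with empty side edges. Attach $R$ at one side and move it to the other. This interchanges the rows, and at either side the new vertex has weight $a_1(R)$. The lemma follows when $a_1(R)\neq0$, and in general by continuity.
\end{proof}

\section{Creation Operators}

Let $k(\alpha)=1-2\Delta\alpha+\alpha^2=\alpha\kappa(\alpha)$. This is bounded below by a positive constant for $\alpha\geqslant0$. If $\lambda_{i+1}\leqslant\nu_i\leqslant\lambda_i+1$ for all $i$, put
\[
B_\alpha(\lambda,\nu)=\alpha^{\sum_i|\lambda_i-\nu_i|}\,k(\alpha)^{e(\lambda,\nu)},\qquad
e(\lambda,\nu)=\#\{i:\lambda_{i+1}<\nu_i\leqslant\lambda_i\}.
\]
Otherwise put $B_\alpha(\lambda,\nu)=0$. Let $C_\beta(\lambda,\nu)=B_\beta(\lambda',\nu')$, where primes denote conjugate partitions. Note that $e(\lambda,\nu)\leqslant d(\lambda)$, the number of removable boxes of $\lambda$. We have $B_\alpha=1+\alpha H+O(\alpha^2)$, where
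\[
(Hf)(\lambda)=\sum_{\nu=\lambda+\Box}f(\nu)+\sum_{\nu=\lambda-\Box}f(\nu)-2\Delta\,d(\lambda)f(\lambda)
\]
is the XXZ Hamiltonian.

Write $(M,\nu)$ for the partition with first row $M$ and remaining rows $\nu$, so $M\geqslant\nu_1$. If $\alpha=1/x$ and $M\geqslant\lambda_1$, then
\begin{equation}\label{row}
T(x)\big(\lambda,(M,\nu)\big)=x^M\,k(\alpha)^{[M>\lambda_1]}\,B_\alpha(\lambda,\nu),
\end{equation}
where the bracket is $1$ if the inequality holds and $0$ if not. Indeed, a row of the strip having $l>0$ boxes contributes $x^l\alpha^2$ if it is joined to the row above it, and $x^lk(\alpha)$ if it is not. The $(i+1)$-st row is joined to the $i$-th exactly when $\nu_i=\lambda_i+1$.

Next let $t_0=1$ and $t_j=\kappa(z)z^{j-1}$ for $j\geqslant1$, so that $\sum_jt_j\alpha^j=\varphi_\alpha(z)$. Separating the first row of a strip from the others gives
\begin{equation}\label{split}
T(z)\big((M,\nu),(M',\rho)\big)=t_{M'-M}\,T(z)(\nu,\rho)\qquad(\rho_1\leqslant M\leqslant M').
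\end{equation}
If $M=\rho_1-1$ the same formula holds with an extra factor $1/z\kappa(z)$. If $M<\rho_1-1$ the entry is zero.

\begin{lemma}\label{intertwine}
If $\alpha z<1$ and $\beta<z$, then
\[
T(z)B_\alpha=\varphi_\alpha(z)\,B_\alpha T(z),\qquad
T(z)C_\beta=\varphi_\beta(z^{-1})\,C_\beta T(z).
\]
Moreover $T(z)H=(H+\kappa(z))\,T(z)$.
\end{lemma}

\begin{proof}
Let $x=1/\alpha>z$. Take the $(\lambda,(M,\nu))$ entry in Lemma~\ref{commute}, divide by $k(\alpha)x^M$, and let $M\to\infty$. By (\ref{row}), the entry of $T(z)T(x)$ tends to $\sum_\mu T(z)(\lambda,\mu)B_\alpha(\mu,\nu)$. In this sum only $\mu_1$ is unbounded, and the terms are $O((\alpha z)^{\mu_1})$.

In the entry of $T(x)T(z)$, write the intermediate partition as $(M-j,\rho)$. By (\ref{row}) and (\ref{split}), the terms with $M-j>\max(\lambda_1,\nu_1)$ equal $t_j\alpha^jB_\alpha(\lambda,\rho)T(z)(\rho,\nu)$. The others contribute $O((\alpha z)^M)$. This proves the first identity. The second is its conjugate, and the third is its coefficient of $\alpha$.
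\end{proof}

We will need to control long products of these operators. Let $\bar k(\alpha)=1+2|\Delta|\alpha+\alpha^2$, and define $\bar B_\alpha$, $\bar C_\alpha$ using $\bar k$ in place of $k$. Let $\dim\lambda$ be the number of standard tableaux of shape $\lambda$, and put
\[
\|f\|_R=\sup_n\;R^{-n}\sum_{|\lambda|=n}\dim\lambda\;|f(\lambda)|.
\]

\begin{lemma}\label{products}
Given $R\geqslant1$ and $S$, there are constants $R'$, $K$ and $\varepsilon>0$ with the following property. If $\Pi$ is a product of operators $\bar B_\alpha$ and $\bar C_\alpha$ whose parameters lie in $[0,\varepsilon]$ and have sum at most $S$, then $\|\Pi f\|_{R'}\leqslant K\|f\|_R$.
\end{lemma}

\begin{proof}
Suppose $\bar B_\alpha(\lambda,\nu)\neq0$ and $|\lambda|=n$, and let $\rho=\lambda\cap\nu$. Then $\lambda/\rho$ is a horizontal strip. Put $i=|\lambda/\rho|$ and $j=|\nu/\rho|$. For fixed $\rho$, the sum of $\dim\lambda$ over such $\lambda$ is at most $\binom ni\dim\rho$ by Pieri's rule. For fixed $\nu$ and $j$, the sum of $\dim\rho$ is at most $\dim\nu$. Therefore, if $\alpha R<1$,
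\[
\sum_{|\lambda|=n}\dim\lambda\;|\bar B_\alpha f(\lambda)|
\leqslant\bar k(\alpha)^n\sum_{i,j}\binom ni\alpha^{i+j}R^{n-i+j}\|f\|_R
=\frac{\bar k(\alpha)^n(R+\alpha)^n}{1-\alpha R}\|f\|_R.
\]
The same holds for $\bar C_\alpha$. For $\alpha\leqslant1$ we have $\bar k(\alpha)(R+\alpha)\leqslant Re^{(2|\Delta|+2)\alpha}$. So we may take $R'=Re^{(2|\Delta|+2)S}$, $\varepsilon=1/2R'$ and $K=e^{2R'S}$.
\end{proof}

\section{Positive Eigenvectors}

By a \emph{positive eigenvector} we mean a function $h\geqslant0$ with $h(\emp)=1$ that is an eigenvector of $T(x)$ for all $x$ in some open interval of $(0,\infty)$. We allow $h$ to have zeros. The eigenvalue is
\begin{equation}\label{hooks}
\Lambda_h(x)=(T(x)h)(\emp)=1+\kappa(x)\sum_{i,j\geqslant0}x^{i-j}\,h(i+1,1^j).
\end{equation}
The sum is a convex function of $\log x$, so the set $I(h)$ of $x>0$ where it converges is an interval. The simplest example is the indicator function $\delta_\emp$ of the empty partition, which has eigenvalue $1$. In this section and the next two we prove the following result.

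\begin{theorem}\label{eigenthm}
For each Thoma parameter $\omega$ with $\alpha_1\beta_1<1$ there is a unique positive eigenvector $h_\omega$ whose eigenvalue on the interval $(\beta_1,1/\alpha_1)$ is the function $\Lambda_\omega$ in (\ref{main}). These eigenvectors are distinct, and there are no others. Moreover $h_\omega$ is the pointwise limit of $F_m/F_m(\emp)$, where
\[
F_m=B_{\alpha_1}C_{\beta_1}\cdots B_{\alpha_m}C_{\beta_m}\,(B_{\gamma/m})^m\,\delta_\emp .
\]
The same is true with $e^{\gamma H}$ in place of $(B_{\gamma/m})^m$.
\end{theorem}

We begin with some estimates. Suppose that $f\geqslant0$ and $T(x)f\leqslant Lf$, with $L\geqslant1$. Adding one box at a time, we see that
\begin{equation}\label{growth}
\sum_{|\lambda|=n}\dim\lambda\;f(\lambda)\leqslant(L/\kappa(x))^nf(\emp).
\end{equation}
If $\rho\cup1^j$ denotes $\rho$ with $j\geqslant1$ boxes added to its first column, then
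\begin{equation}\label{column}
f(\rho\cup1^j)\leqslant(L/\kappa(x))\,x^{j-1}f(\rho).
\end{equation}
For fixed $\lambda$, every $\nu$ with $B_\alpha(\lambda,\nu)\neq0$ has the form $\rho\cup1^j$ with $\rho$ in a finite set, and $B_\alpha(\lambda,\nu)=O(\alpha^j)$. So if $\alpha x<1$, the series $(B_\alpha f)(\lambda)$ is dominated by a geometric series. Together with Lemma~\ref{intertwine}, this shows that $B_\alpha h$ is a multiple of a positive eigenvector whenever $h$ is one and $I(h)$ meets $(0,1/\alpha)$. Its eigenvalue there is $\varphi_\alpha\Lambda_h$. The conjugate statement holds for $C_\beta$.

\begin{lemma}\label{moments}
If $f\geqslant0$ and $T(x)f\leqslant Lf$, then
\[
\sum_\mu T(x)(\lambda,\mu)\,\theta^{|\mu/\lambda|}f(\mu)\leqslant2Lf(\lambda)
\]
for all $\lambda$. Here $\theta>1$ depends only on $x$ and $L$, and does so continuously.
\end{lemma}

\begin{proof}
Let $\mu/\lambda$ be a strip with $s$ boxes. List them column by column from the left, reading each column downwards. There are $\binom{s+j}j$ ways to cut the list into $j+1$ possibly empty segments, and each gives a term of $T(x)^{j+1}(\lambda,\mu)$. One cut separates at most three adjacent pairs, and separating a pair multiplies the weight by $\kappa(x)x^{\pm1}$. With $\sigma=\min(1,\kappa(x)x,\kappa(x)/x)^3$ we obtain
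\[
\sum_\mu T(x)(\lambda,\mu)\binom{|\mu/\lambda|+j}jf(\mu)\leqslant\sigma^{-j}L^{j+1}f(\lambda).
\]
Multiply by $(\sigma/2L)^j$ and sum over $j$. This gives the lemma with $\theta=(1-\sigma/2L)^{-1}$.
\end{proof}

If $\kappa(z)/\kappa(x)$, $z/x$ and $x/z$ are all at most $\theta$, then $T(z)(\lambda,\mu)\leqslant\theta^{|\mu/\lambda|}T(x)(\lambda,\mu)$. For such $z$ it follows that
\begin{equation}\label{dominate}
T(z)f\leqslant2Lf.
\end{equation}

\begin{lemma}\label{interval}
Let $h$ be a positive eigenvector. Then $I(h)$ is open, $T(x)h=\Lambda_h(x)h$ for all $x\in I(h)$, and $\Lambda_h$ tends to infinity at any endpoint of $I(h)$ other than $0$ or $\infty$.
\end{lemma}

\begin{proof}
Let $J$ be a maximal open interval on which $h$ is an eigenvector. Suppose that $\Lambda_h$ is bounded along a sequence in $J$ tending to an endpoint $x_1\in(0,\infty)$. By (\ref{dominate}), $T(z)h$ is finite for $z$ in a neighborhood of $x_1$. For fixed $\lambda$ the number of components of a strip $\mu/\lambda$ is bounded. So $(T(z)h)(\lambda)$ is a finite sum of powers of $\kappa(z)$ times Laurent series with nonnegative coefficients, and it is analytic on any open interval where it is finite. The eigenvector equation therefore continues past $x_1$, which is a contradiction. Thus $\Lambda_h\to\infty$ at $x_1$, and $J=I(h)$ by the convexity of the sum in (\ref{hooks}).
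\end{proof}

In particular, $I(h)$ is determined by the restriction of $\Lambda_h$ to any open subinterval.

\begin{lemma}\label{compact}
Let $h_m$ be positive eigenvectors whose eigenvalues converge pointwise on an open interval to a finite function $\Lambda$. Then a subsequence converges pointwise to a positive eigenvector with eigenvalue $\Lambda$ on that interval.
\end{lemma}

\begin{proof}
The $h_m$ are pointwise bounded by (\ref{growth}). By Lemma~\ref{moments}, the series $(T(x)h_m)(\lambda)$ converges uniformly for large $m$, so we may pass to the limit.
\end{proof}

\section{Removing Poles}

\begin{proposition}\label{pole}
Let $h$ be a positive eigenvector, and suppose that $I(h)$ has a finite right endpoint $1/\alpha$. Then $h$ is a multiple of $B_\alpha h^-$, where $h^-$ is a positive eigenvector with eigenvalue $\Lambda_h/\varphi_\alpha$ on $I(h)$.
\end{proposition}

\begin{proof}
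Write $\Lambda=\Lambda_h$. For $x\in I(h)$ put
\[
g_x(\nu)=\frac1{\Lambda(x)}\sum_{M\geqslant\nu_1}x^Mh(M,\nu).
\]
We will let $x$ increase to $1/\alpha$. By (\ref{hooks}), $g_x(\emp)\leqslant1+x/\kappa(x)$ remains bounded. By Lemma~\ref{interval}, $\Lambda(x)\to\infty$, so each individual term in $g_x(\nu)$ tends to zero.

Fix $z\in I(h)$ and take $x>z$. Multiply the equation $\Lambda(z)h(M,\nu)=(T(z)h)(M,\nu)$ by $x^M/\Lambda(x)$ and sum over $M$. By (\ref{split}),
\begin{equation}\label{slice}
\Lambda(z)g_x(\nu)=\sum_\rho T(z)(\nu,\rho)\,\frac1{\Lambda(x)}\sum_{M'\geqslant\rho_1}W\,x^{M'}h(M',\rho).
\end{equation}
Here, with $l=M'-\rho_1$,
\[
W=\sum_{j=0}^lt_jx^{-j}+[\rho_1>\nu_1]\,\frac{t_{l+1}x^{-l-1}}{z\kappa(z)}.
\]
We have $W\geqslant1$, and $W$ is bounded for $x$ near $1/\alpha$. Also $W\to\varphi_\alpha(z)$ as $x\to1/\alpha$ and $l\to\infty$.

Since $W\geqslant1$, we have $T(z)g_x\leqslant\Lambda(z)g_x$. By (\ref{growth}) the $g_x$ are pointwise bounded, so along some sequence $x\to1/\alpha$ they converge to a function $g$. For fixed $\rho$, the terms in (\ref{slice}) with bounded $M'$ disappear in the limit, so the coefficient of $T(z)(\nu,\rho)$ tends to $\varphi_\alpha(z)g(\rho)$. Lemma~\ref{moments}, applied to $g_x$, shows that the sum over $\rho$ converges uniformly in $x$. Hence
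\[
\Lambda(z)\,g=\varphi_\alpha(z)\,T(z)g\qquad\text{for all }z\in I(h).
\]

On the other hand, (\ref{row}) turns the eigenvector equation at $x$ into
\[
h(\lambda)=\sum_\nu B_{1/x}(\lambda,\nu)\,\frac1{\Lambda(x)}\sum_{M\geqslant\max(\lambda_1,\nu_1)}k(1/x)^{[M>\lambda_1]}\,x^Mh(M,\nu).
\]
The coefficient of $B_{1/x}(\lambda,\nu)$ is $O(g_x(\nu))$ and tends to $k(\alpha)g(\nu)$. By (\ref{column}), applied to $g_x$ at the fixed point $z<1/\alpha$, the sum over $\nu$ is dominated by a geometric series. Therefore $h=k(\alpha)B_\alpha g$. In particular $g\neq0$, so $g(\emp)>0$ by (\ref{growth}). Take $h^-=g/g(\emp)$.
\end{proof}

The interval $I(h^-)$ contains $I(h)$. It has the same left endpoint, because $\varphi_\alpha$ is bounded near that endpoint if it is positive. By conjugation, a positive left endpoint $\beta$ may be removed in the same way using $C_\beta$.

Starting from $h^{(0)}=h$, we now define positive eigenvectors $h^{(m)}$ by
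\begin{equation}\label{iterate}
I(h^{(m-1)})=(\beta_m,1/\alpha_m),\qquad h^{(m-1)}\propto B_{\alpha_m}C_{\beta_m}h^{(m)}.
\end{equation}
If $\alpha_m$ or $\beta_m$ is zero, the corresponding operator is the identity. Both sequences are weakly decreasing. Every eigenvalue is at least $1$, and $\varphi_\alpha\geqslant1+\alpha\kappa$, so $\sum(\alpha_m+\beta_m)<\infty$. Thus the intervals $I(h^{(m)})$ exhaust $(0,\infty)$, and the eigenvalues of the $h^{(m)}$ decrease to a function that is finite everywhere. By Lemma~\ref{compact}, that function is the eigenvalue of a positive eigenvector. It remains to understand such eigenvectors.

\section{Eigenvectors without Poles}

Until the end of Proposition~\ref{wallprop}, $h$ is a positive eigenvector with $I(h)=(0,\infty)$ and $\Lambda=\Lambda_h$. Put
\[
m_n=\sum_{|\lambda|=n}\dim\lambda\;h(\lambda),\qquad\gamma=\limsup_n\,m_n^{1/n}.
\]
By (\ref{growth}) we have $m_n\leqslant R^n$ for some $R\geqslant1$, so $\gamma$ is finite.

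\begin{lemma}\label{thin}
Let $A,\delta>0$. The sum of $\dim\lambda\;h(\lambda)$ over the partitions with $|\lambda|\leqslant AN$ and $\lambda_1+\lambda_1'>\delta N$ tends to zero faster than any exponential in $N$.
\end{lemma}

\begin{proof}
By conjugation it is enough to treat those with $\lambda_1>\delta N/2$. Choose an integer $l\geqslant4A/\delta$. Then $\lambda_{l+1}\leqslant\delta N/4$, so for some $i\leqslant l$ we have $\lambda_i-\lambda_{i+1}\geqslant j$, where $j=\lceil\delta N/4l\rceil$. Remove $j$ boxes from the $i$-th row to obtain a partition $\rho$. By Pieri's rule $\dim\lambda\leqslant2^{AN}\dim\rho$. For every $z>0$ we have $\kappa(z)z^{j-1}h(\lambda)\leqslant\Lambda(z)h(\rho)$. So the sum is at most
\[
l\,2^{AN}\,\frac{\Lambda(z)}{\kappa(z)}\,z^{1-j}\sum_{n\leqslant AN}R^n,
\]
and $z$ may be taken as large as we please.
\end{proof}

\begin{proposition}\label{expprop}
We have $\Lambda(x)=e^{\gamma\kappa(x)}$.
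\end{proposition}

\begin{proof}
Fix $x$ and omit it from the notation. We will estimate the terms in
\begin{equation}\label{power}
\Lambda^N=\sum_\lambda T^N(\emp,\lambda)\,h(\lambda).
\end{equation}
Let $|\lambda|=n$. Then $T^N(\emp,\lambda)$ is a sum over the fillings $\tau$ of $\lambda$ by $0,\cdots,N-1$ that increase weakly along rows and columns and have no constant $2\times2$ square. Call a box \emph{tied} if its entry equals that of its left or upper neighbor. A filling with no tied boxes has weight $\kappa^n$. A filling with $s$ tied boxes has weight at most $\kappa^nK^s$, where $K=\max(1,x/\kappa,1/x\kappa)^2$.

Suppose that $\lambda_1+\lambda_1'\leqslant\delta N$, with $0<\delta<1$. We claim that
\begin{equation}\label{volume}
(1-\delta)^n\leqslant\frac{n!\;T^N(\emp,\lambda)}{(\kappa N)^n\dim\lambda}\leqslant(1+2K\sqrt\delta)^n(1+\sqrt\delta)^n.
\end{equation}
Recall that the weakly increasing real fillings $u$ with values in $[0,v)$ form a region of volume $v^n\dim\lambda/n!$. Take $v=(1-\delta)N$ and send $u$ to the filling $\lfloor u(i,j)\rfloor+i+j-2$. This has no tied boxes and its entries are less than $N$. The fibers of the map have volume at most $1$, which gives the lower bound.

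For the upper bound, let the \emph{pattern} of $\tau$ record the tied boxes, together with one neighbor to which each is tied. A filling with a given pattern is determined by its untied entries. Let $Q=\delta^{-1/2}$. Associate with $\tau$ the set of real fillings $u$ for which
\[
u(i,j)-\tau(i,j)-Q(i+j-2)
\]
lies in $[0,Q)$ at the tied boxes and in $[0,1)$ at the others. These $u$ are increasing and have values in $[0,(1+\sqrt\delta)N)$. For a fixed pattern with $s$ tied boxes, the sets are disjoint and each has volume $Q^s$. The sum of $(K/Q)^s$ over all patterns is at most $(1+2K/Q)^n$. This proves (\ref{volume}).

The remaining terms in (\ref{power}) are negligible. Iterating Lemma~\ref{moments} gives
\begin{equation}\label{size}
\sum_\lambda T^N(\emp,\lambda)\,\theta^{|\lambda|}h(\lambda)\leqslant(2\Lambda)^N,
\end{equation}
so for large $A$ the terms with $|\lambda|>AN$ contribute $o(1)$. For any $\lambda$ there are at most $2^{n+N}\dim\lambda$ weakly increasing fillings. So by Lemma~\ref{thin}, the terms with $|\lambda|\leqslant AN$ and $\lambda_1+\lambda_1'>\delta N$ also contribute $o(1)$.

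Given $\varepsilon>0$, choose $\delta$ so that the upper bound in (\ref{volume}) is at most $(1+\varepsilon)^n$. Then
\[
\Lambda^N\leqslant o(1)+\sum_nm_n\frac{((1+\varepsilon)\kappa N)^n}{n!}=O\big(e^{(1+\varepsilon)(\gamma+\varepsilon)\kappa N}\big).
\]
Hence $1\leqslant\Lambda\leqslant e^{\gamma\kappa}$, and we are done if $\gamma=0$.

If $\gamma>0$, let $n\to\infty$ through values with $m_n^{1/n}\to\gamma$, and take $N=\lceil n/\gamma\kappa\rceil$. By Lemma~\ref{thin} and the lower bound in (\ref{volume}), for large $n$ we have
\[
\Lambda^N\geqslant\frac{m_n}2\cdot\frac{((1-\delta)\kappa N)^n}{n!}.
\]
Taking $n$-th roots gives $\Lambda^{1/\gamma\kappa}\geqslant(1-\delta)e$. Now let $\delta\to0$.
\end{proof}

\begin{proposition}\label{wallprop}
The function $h$ is a multiple of $e^{\gamma H}\delta_\emp$.
\end{proposition}

\begin{proof}
We first show that $e^{tH}h$ is defined for all $t$. By (\ref{row}), $T(z)(\nu,(M,\nu))\geqslant z^Mk_0^{|\nu|+1}$, where $k_0\in(0,1]$ is a lower bound for $k$ on $[0,\infty)$. Taking $z=M$ and using Proposition~\ref{expprop}, we obtain
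\[
h(M,\nu)\leqslant e^{\gamma\kappa(M)}M^{-M}k_0^{-|\nu|-1}h(\nu)\qquad(M\geqslant1).
\]
So if we define
\[
q_n(f)=\sum_{M+|\nu|=n}M!\,\dim\nu\;|f(M,\nu)|,
\]
then $q_n(h)\leqslant A_0r_0^n$ for some $A_0,r_0\geqslant1$.

Let $|H|$ be the matrix of absolute values of the entries of $H$. The sum of the weight $M!\dim\nu$ over all ways of adding a box to a partition of $n-1$ is at most $n+1$ times the original weight. The sum over all ways of removing a box is at most twice the original weight. Therefore
\[
q_n(|H|f)\leqslant(n+1)q_{n-1}(f)+2|\Delta|n\,q_n(f)+2q_{n+1}(f),
\]
with $q_{-1}=0$. Let $r(t)$ and $A(t)$ solve $r'=2+2|\Delta|r$ and $A'=2rA$ with initial values $r_0$ and $A_0$. They exist for all $t\geqslant0$. The functions $y_n=Ar^n$, with $y_{-1}=0$, satisfy $y_n'\geqslant(n+1)y_{n-1}+2|\Delta|ny_n+2y_{n+1}$. Induction on the partial sums of the exponential series now gives
\begin{equation}\label{flow}
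q_n(e^{t|H|}h)\leqslant A(t)r(t)^n\qquad(t\geqslant0).
\end{equation}

Thus $f=e^{-\gamma H}h$ is given by an absolutely convergent series, and $h=e^{\gamma H}f$. We must show that $f$ is supported at $\emp$. Write $A=A(\gamma)$ and $r=r(\gamma)$. By (\ref{flow}), $(e^{\gamma|H|}h)(\mu)\leqslant Ar^{|\mu|}/\mu_1!$. A strip added to a fixed partition can be long only in the first row and the first column, so $T(x)e^{\gamma|H|}h$ is finite for $x>r$. For such $x$, Lemma~\ref{intertwine} and Proposition~\ref{expprop} give
\[
T(x)f=e^{-\gamma(H+\kappa(x))}T(x)h=f.
\]

Expand $k(\alpha)B_\alpha=1+\sum_{j\geqslant1}\alpha^jG_j$. Put $f_N(\nu)=f(N,\nu)$ if $\nu_1\leqslant N$, and $f_N(\nu)=0$ otherwise. For $N\geqslant\max(\lambda_1,1)$, formula (\ref{row}) shows that the coefficient of $x^N$ in the Laurent series $(T(x)f)(\lambda)$ is
\[
f_N(\lambda)+\sum_{j\geqslant1}(G_jf_{N+j})(\lambda).
\]
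Since the series is constant, this coefficient vanishes. Hence $|f_N|\leqslant\sum_{j\geqslant1}|G_j|\,|f_{N+j}|$ for all $N\geqslant1$. Also $\sum_j\varepsilon^j|G_j|\leqslant\bar k(\varepsilon)\bar B_\varepsilon$ for any $\varepsilon>0$. Iterating $s$ times, we obtain
\[
|f_N|\leqslant\big(\bar k(\varepsilon)\bar B_\varepsilon\big)^s\sum_{J\geqslant s}\varepsilon^{-J}|f_{N+J}|.
\]
Take $\varepsilon=2er/s$. By (\ref{flow}), $\|f_{N+J}\|_r\leqslant Ar^{N+J}/J!$. Since $J!\geqslant(s/e)^J$, the sum over $J$ has $\|\cdot\|_r$ norm at most $Ar^N2^{1-s}$. The factor $\bar k(\varepsilon)^s$ is bounded as $s\to\infty$, and Lemma~\ref{products} applies to $\bar B_\varepsilon^s$ with $S=2er$. Letting $s\to\infty$, we conclude that $f_N=0$ for all $N\geqslant1$.
\end{proof}

We can now prove Theorem~\ref{eigenthm}. Let $h$ be any positive eigenvector, and define $\alpha_m$, $\beta_m$ and $h^{(m)}$ by (\ref{iterate}). By Proposition~\ref{expprop}, the eigenvalues of the $h^{(m)}$ decrease to $e^{\gamma\kappa}$ for some $\gamma\geqslant0$. Thus $\Lambda_h=\Lambda_\omega$ on $I(h)=(\beta_1,1/\alpha_1)$. The parameters are read off from the eigenvalue by (\ref{iterate}), so different $\omega$ belong to different eigenvectors. By Lemma~\ref{compact} and Proposition~\ref{wallprop}, $h^{(m)}$ converges pointwise to the normalization of $e^{\gamma H}\delta_\emp$.

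For uniqueness, suppose that $\tilde h$ has the same eigenvalue as $h$. Then $h^{(m)}-\tilde h^{(m)}\to0$ pointwise. By (\ref{growth}) these differences are bounded in some norm $\|\cdot\|_R$, so they tend to zero in $\|\cdot\|_{2R}$. Choose $l$ so large that Lemma~\ref{products} applies to all the products
\[
\Pi_m=B_{\alpha_{l+1}}C_{\beta_{l+1}}\cdots B_{\alpha_m}C_{\beta_m}.
\]
We have $\Pi_mh^{(m)}=u_mh^{(l)}$ and $\Pi_m\tilde h^{(m)}=\tilde u_m\tilde h^{(l)}$, with constants $u_m,\tilde u_m\geqslant1$. By Lemma~\ref{products}, $u_mh^{(l)}-\tilde u_m\tilde h^{(l)}\to0$. Evaluation at $\emp$ gives $u_m-\tilde u_m\to0$. Hence $h^{(l)}=\tilde h^{(l)}$, and so $h=\tilde h$.

For existence, let $\omega$ be given with $\alpha_1\beta_1<1$. By the remarks following (\ref{column}), $F_m/F_m(\emp)$ is a positive eigenvector for large $m$. Since $\varphi_{\gamma/m}^m\to e^{\gamma\kappa}$, its eigenvalue tends to $\Lambda_\omega$ on $(\beta_1,1/\alpha_1)$. Lemma~\ref{compact} produces $h_\omega$, and by uniqueness the whole sequence converges to it. In particular $e^{\gamma H}\delta_\emp$ is a multiple of a positive eigenvector, so the same argument applies with $e^{\gamma H}$ in place of $(B_{\gamma/m})^m$. This completes the proof.

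\section{Schur Functions}

Suppose for a moment that $\Delta=0$. By Pieri's rules \cite{Macdonald},
\[
\sum_\mu T(x)(\lambda,\mu)\,s_\mu=\Big(\sum_js_{(j)}x^j\Big)\Big(\sum_js_{(1^j)}x^{-j}\Big)s_\lambda .
\]
So $\lambda\mapsto s_\lambda(\omega)$ is a positive eigenvector with eigenvalue $\Lambda_\omega$, and $h_\omega(\lambda)=s_\lambda(\omega)$.

Now let $\psi$ be any homomorphism that is nonnegative on Schur functions. After rescaling we may assume that $\psi(s_{(1)})<1$. Both $\psi(s_{(j)})$ and $\psi(s_{(1^j)})$ are at most $\psi(s_{(1)})^j$, so the two series converge near $x=1$. Thus $\lambda\mapsto\psi(s_\lambda)$ is a positive eigenvector, and Theorem~\ref{eigenthm} gives $\psi(s_\lambda)=s_\lambda(\omega)$ for some $\omega$. This is the Edrei-Thoma theorem.

For general $\Delta<1$ the identity $h_\omega(\lambda)=s_\lambda(\omega)$ survives on the exponential scale.

\begin{theorem}\label{schurthm}
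Let $\alpha_1\beta_1<1$. For every $\varepsilon>0$ there is a constant $K$ such that, for all $\lambda$,
\[
K^{-1}e^{-\varepsilon|\lambda|}s_\lambda(\omega)\leqslant h_\omega(\lambda)\leqslant Ke^{\varepsilon|\lambda|}s_\lambda(\omega).
\]
\end{theorem}

\begin{proof}
Let $\Gamma_\alpha(\lambda,\rho)=\alpha^{|\lambda/\rho|}$ if $\lambda/\rho$ is a horizontal strip, and let $E_\alpha(\rho,\nu)=\alpha^{|\nu/\rho|}$ if $\nu/\rho$ is a vertical strip. The other entries of these matrices are zero. Applied to the function $\lambda\mapsto s_\lambda(\tilde\omega)$, the operator $\Gamma_\alpha$ adjoins $\alpha$ to the parameters $\tilde\alpha_i$. If $\tilde\gamma=0$ and $\alpha\tilde\beta_1<1$, the operator $E_\alpha$ multiplies this function by $\prod_i(1+\alpha\tilde\alpha_i)/(1-\alpha\tilde\beta_i)$.

For bounded $\alpha$ we have $\log k(\alpha)=O(\alpha)$. Also $d(\lambda)\leqslant\sqrt{2|\lambda|}$. So for every $\eta>0$ there is a $K_1$ such that
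\[
e^{-\alpha(\eta|\lambda|+K_1)}\,\Gamma_\alpha(\lambda,\nu)\leqslant B_\alpha(\lambda,\nu)\leqslant e^{\alpha(\eta|\lambda|+K_1)}\,(\Gamma_\alpha E_\alpha)(\lambda,\nu).
\]
The conjugate inequalities hold for $C_\beta$. Multiplying $s_\lambda(\tilde\omega)$ by $t^{|\lambda|}$ multiplies all the parameters by $t$, and $s_\lambda(\tilde\omega)$ is increasing in each parameter.

Let $S=\gamma+\sum(\alpha_i+\beta_i)$, and choose $\eta$ with $\eta S\leqslant\varepsilon$ and $e^{\eta S}\alpha_1\beta_1<1$. Let $\omega_m$ have the $\alpha$-parameters $\alpha_1,\cdots,\alpha_m$ together with $m$ copies of $\gamma/m$, the $\beta$-parameters $\beta_1,\cdots,\beta_m$, and last parameter $0$. Apply the inequalities to the factors of $F_m$ one at a time. For large $m$, a factor with parameter $\alpha$ contributes a constant $e^{O(\alpha)}$ and rescales the parameters by $e^{\pm\eta\alpha}$. Hence
\[
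K_2^{-1}e^{-\eta S|\lambda|}s_\lambda(\omega_m)\leqslant F_m(\lambda)\leqslant K_2e^{\eta S|\lambda|}s_\lambda(\omega_m),
\]
with $K_2$ independent of $m$. Divide by $F_m(\emp)$ and let $m\to\infty$.
\end{proof}

\section{Gibbs Measures}\label{gibbssec}

We now fix the Boltzmann weights, and with them the number $x$ in (\ref{params}). Write $T=T(x)$ and $\Lambda_\omega=\Lambda_\omega(x)$. The partitions that can be reached from $\emp$ in $n$ steps form the set $Y_n$ of those having at most $n$ boxes on the main diagonal. A measure is Gibbs exactly when
\[
P\big(\lambda(1),\cdots,\lambda(n)\big)=h_n(\lambda(n))\prod_{j=1}^nT\big(\lambda(j-1),\lambda(j)\big)
\]
for functions $h_n\geqslant0$ on $Y_n$ with $h_0(\emp)=1$ and
\begin{equation}\label{harmonic}
h_n=Th_{n+1}\quad\text{on }Y_n.
\end{equation}
If $\alpha_1<1/x$ and $\beta_1<x$, then $h_n=\Lambda_\omega^{-n}h_\omega$ defines a Gibbs measure $P_\omega$. It is the Markov chain with transition probabilities $T(\lambda,\mu)h_\omega(\mu)/\Lambda_\omega h_\omega(\lambda)$.

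Put
\[
v(\alpha,x)=\alpha\frac{\partial}{\partial\alpha}\log\varphi_\alpha(x)
=\frac{\alpha\,\kappa(x)}{(1-\alpha x)(1-2\Delta\alpha+\alpha/x)}.
\]
This is strictly increasing for $0\leqslant\alpha<1/x$, since $\varphi_\alpha(x)$ is a power series in $\alpha$ with positive coefficients.

\begin{theorem}\label{llnthm}
Almost surely with respect to $P_\omega$, we have
\[
\frac{\lambda_i(N)}N\to v(\alpha_i,x),\qquad\frac{\lambda_i'(N)}N\to v(\beta_i,x^{-1})
\]
for every $i$, and
\[
\frac{|\lambda(N)|}N\to\gamma\kappa(x)+\sum_i\big(v(\alpha_i,x)+v(\beta_i,x^{-1})\big).
\]
\end{theorem}

\begin{proof}
The estimate (\ref{size}) holds for every positive eigenvector. It shows that for some $A$, almost surely $|\lambda(N)|\leqslant AN$ for large $N$. Let $\tilde\omega$ be another parameter for which $P_{\tilde\omega}$ is defined. By Theorem~\ref{schurthm},
\[
s_\lambda(\tilde\omega)\,P_\omega(\lambda(N)=\lambda)\leqslant Ke^{\varepsilon|\lambda|}\,(\Lambda_{\tilde\omega}/\Lambda_\omega)^N\,s_\lambda(\omega)\,P_{\tilde\omega}(\lambda(N)=\lambda),
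\]
where $\varepsilon>0$ is arbitrary and $K$ does not depend on $\lambda$ or $N$. By the Borel-Cantelli lemma, almost surely
\begin{equation}\label{tilt}
\limsup_N\frac1N\log\frac{s_{\lambda(N)}(\tilde\omega)}{s_{\lambda(N)}(\omega)}\leqslant\log\frac{\Lambda_{\tilde\omega}}{\Lambda_\omega}.
\end{equation}
Taking $\tilde\omega=t\omega$ and letting $t\to1$ from both sides gives the limit of $|\lambda(N)|/N$.

For the rows, let $\lambda^{>m}$ be $\lambda$ without its first $m$ rows, and let $\omega^{>m}$ be $\omega$ without $\alpha_1,\cdots,\alpha_m$. We claim that if $\alpha_m>\alpha_{m+1}$, then
\begin{equation}\label{top}
s_\lambda(\omega)=\alpha_1^{\lambda_1}\cdots\alpha_m^{\lambda_m}\;s_{\lambda^{>m}}(\omega^{>m})\;(|\lambda|+2)^{O(1)}.
\end{equation}
Indeed, $s_\lambda(\omega)=\sum_\mu s_\mu(\alpha_1,\cdots,\alpha_m)s_{\lambda/\mu}(\omega^{>m})$, and the term $\mu=(\lambda_1,\cdots,\lambda_m)$ gives the lower bound. For the upper bound, there are polynomially many terms, and $s_\mu(\alpha_1,\cdots,\alpha_m)$ is at most a polynomial in $|\lambda|$ times $\prod\alpha_i^{\mu_i}$. Moreover
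\[
s_{\lambda/\mu}(\omega^{>m})\leqslant s_{\lambda^{>m}}(\omega^{>m})\prod_{i\leqslant m}s_{(\lambda_i-\mu_i)}(\omega^{>m}),
\]
and $s_{(j)}(\omega^{>m})=O(\alpha_m^j)$. This proves (\ref{top}).

Suppose $\alpha_j>0$, and obtain $\tilde\omega$ by multiplying $\alpha_1,\cdots,\alpha_j$ by $t>1$. Use (\ref{top}) with some $m\geqslant j$, and let $t\to1$ in (\ref{tilt}). This gives
\[
\limsup_N\frac{\lambda_1(N)+\cdots+\lambda_j(N)}N\leqslant\sum_{i\leqslant j}v(\alpha_i,x).
\]
If $\alpha_j>\alpha_{j+1}$ we may also take $t<1$, so the limit exists and equals the right-hand side. Thus in each block of equal nonzero $\alpha_i$, the sum of the rows has the asserted speed, and the longest row has at most the asserted speed. It follows that every row in the block has that speed.

Finally suppose that exactly $m$ of the $\alpha_i$ are nonzero. For small $\eta>0$ let $\omega_\eta$ be obtained by setting $\alpha_{m+1}=\eta$. Since $s_\lambda(\omega)\leqslant s_\lambda(\omega_{\eta/2})$, formula (\ref{top}) shows that $s_\lambda(\omega_\eta)/s_\lambda(\omega)$ is at least $2^{\lambda_{m+1}}$ divided by a polynomial in $|\lambda|$. By (\ref{tilt}), $\limsup\lambda_{m+1}(N)/N\leqslant\log_2\varphi_\eta(x)$, which tends to zero with $\eta$. The statement about columns follows by conjugation.
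\end{proof}

We will use two general facts about Gibbs measures on the paths of a weighted graded graph with countable levels. Every such measure is a mixture of extreme ones (Dynkin \cite{Dynkin}). And if $(h_n)$ is extreme, then any nonnegative solution of (\ref{harmonic}) that is bounded by a multiple of $(h_n)$ is proportional to it, as follows at once from the definition.

Before applying Theorem~\ref{eigenthm} we must exclude states in which a path crosses the middle of every row.

\begin{proposition}\label{diagonal}
There is no Gibbs measure under which, almost surely, $\lambda(n)$ has $n$ boxes on the main diagonal for every $n$.
\end{proposition}

\begin{proof}
By conjugation we may assume $x\geqslant1$. A partition $\lambda$ with $n$ diagonal boxes is described by the partitions $\xi=(\lambda_i-n)_{i\leqslant n}$ and $\xi^*=(\lambda_i'-n)_{i\leqslant n}$. If $\mu$ has $n+1$ diagonal boxes and is described by $\zeta$ and $\zeta^*$, then
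\begin{equation}\label{durfee}
T(x)(\lambda,\mu)=\kappa(x)\,B_x(\zeta,\xi)\,B_{1/x}(\zeta^*,\xi^*).
\end{equation}
To see this, note that for $i\leqslant n$ the $i$-th row of the strip has $\zeta_i+1-\xi_i$ boxes, and is joined to the row below it exactly when $\xi_i=\zeta_{i+1}$. It therefore contributes $x^{|\zeta_i-\xi_i|-1}$, multiplied by $k(x)$ if $\zeta_{i+1}<\xi_i\leqslant\zeta_i$. The boxes to the right of the new diagonal box contribute $x^{\zeta_{n+1}}$. The product is $x^{-n}B_x(\zeta,\xi)$. The other half of the strip contributes $x^nB_{1/x}(\zeta^*,\xi^*)$, and the component meeting the diagonal contributes $\kappa(x)$.

Apply Lemma~\ref{commute} and (\ref{durfee}) to two consecutive steps whose initial and final starred partitions are empty. Since $(B_\alpha B_\beta)(\emp,\emp)=1+\alpha\beta$ is symmetric, we find that $B_xB_z=B_zB_x$.

Suppose that a measure as in the statement exists. Forgetting $\xi^*$, we obtain nonnegative functions $g_n$ on the partitions with at most $n$ rows, satisfying $g_0=1$ and
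\[
g_n(\xi)=\sum_\zeta B_x(\zeta,\xi)\,g_{n+1}(\zeta).
\]
We may replace $(g_n)$ by an extreme solution of these equations. Since $x>\Delta$, we have $0\leqslant B_\alpha\leqslant B_x$ for $\alpha$ slightly less than $x$. The functions $\sum_\zeta B_\alpha(\zeta,\xi)g_{n+1}(\zeta)$ are then bounded by $g_n(\xi)$, and they form another solution because $B_\alpha$ commutes with $B_x$. Hence
\begin{equation}\label{quadrant}
\sum_\zeta B_\alpha(\zeta,\xi)\,g_{n+1}(\zeta)=\Phi(\alpha)\,g_n(\xi),\qquad\Phi(\alpha)=\sum_j\alpha^jg_1((j)).
\end{equation}
Both sides are holomorphic for $|\alpha|<x$, since $e(\zeta,\xi)\leqslant n$. So (\ref{quadrant}) holds in that disc. The function $\Phi$ is not identically zero, because $\Phi(x)=1$.

Setting $\alpha=0$ gives $g_{n+1}(\xi)=\Phi(0)g_n(\xi)$ when $\xi$ has at most $n$ rows. If $\Phi(0)=0$, then each $g_n$ is supported on partitions with exactly $n$ rows. Since $B_\alpha(\zeta+1^{n+1},\xi+1^n)=\alpha B_\alpha(\zeta,\xi)$, the functions $\xi\mapsto g_n(\xi+1^n)$ then satisfy (\ref{quadrant}) with $\Phi(\alpha)/\alpha$ in place of $\Phi(\alpha)$, and the first of them is still $1$. After finitely many such replacements we may assume that $\Phi(0)>0$.

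Now $g(\xi)=\Phi(0)^{-n}g_n(\xi)$ is independent of $n$. The coefficient of $\alpha$ in (\ref{quadrant}) gives $Hg=Eg$ for a real number $E$. If $g$ vanished at a partition it would vanish at all its neighbors, so $g>0$ everywhere.

Let $\mathcal F$ be the set of partitions with $m$ rows such that $(m-i)L<\xi_i\leqslant(m-i+1)L$ for each $i$. On this set $d(\xi)=m$, and an element has on average $2m(1-1/L)$ neighbors in $\mathcal F$. Average the equation $E=(Hg)(\xi)/g(\xi)$ over $\mathcal F$, discard the neighbors outside $\mathcal F$, and use $g(\zeta)/g(\xi)+g(\xi)/g(\zeta)\geqslant2$. We obtain
\[
E\geqslant2m\,(1-1/L-\Delta).
\]
Since $\Delta<1$, this is impossible for large $L$ and $m$.
\end{proof}

\begin{theorem}\label{gibbsthm}
Let the Boltzmann weights be positive with $\Delta<1$, and let $x$ be as in (\ref{params}). The extreme Gibbs measures are exactly the $P_\omega$, where $\omega$ runs through the Thoma parameters with $\alpha_1<1/x$ and $\beta_1<x$. Every Gibbs measure is uniquely a mixture of these.
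\end{theorem}

\begin{proof}
Let $(h_n)$ be extreme. The restrictions of $h_{n+1}$ to $Y_n$ also solve (\ref{harmonic}), and they are bounded by $h_n$ because $T(\lambda,\lambda)=1$. So $h_{n+1}=uh_n$ on $Y_n$ for a constant $u\geqslant0$. If $u=0$, then almost surely $\lambda(n+1)\notin Y_n$ for every $n$, contrary to Proposition~\ref{diagonal}. Thus $u>0$. The function $h=u^{-n}h_n$ is then defined on all partitions, and $Th=u^{-1}h$.

For $z$ near $x$ we have $T(z)h\leqslant2u^{-1}h$ by (\ref{dominate}). By Lemma~\ref{commute}, the functions $u^nT(z)h$ solve (\ref{harmonic}). By extremality, $T(z)h$ is proportional to $h$. So $h$ is a positive eigenvector with $x\in I(h)$, and Theorem~\ref{eigenthm} shows that the measure is some $P_\omega$.

It follows that every Gibbs measure is a mixture of the $P_\omega$. The limits in Theorem~\ref{llnthm} determine $\omega$, so the mixing measure can be recovered from the distribution of these limits. Hence it is unique, and in particular each $P_\omega$ is extreme.
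\end{proof}

\end{document}
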